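# The height of watermelons with wall and long steps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $p$ vicious walkers on the half-line whose steps follow an arbitrary symmetric law with support $\{\pm1,\dots,\pm R\}$. We prove that the height of the corresponding watermelons of length $2n$ has GOE Tracy–Widom fluctuations of order $n^{1/2}p^{-1/6}$, and that the upper branches converge to the Airy line ensemble, for all $p$ between $(\log n)^A$ and $n/(\log n)^A$. For $R\ge2$ the walkers can jump over each other, and the usual determinant formulae fail. Our proof uses neither monotone couplings nor log-concavity. It rests on a regularity theory for a variational problem, and on a switching inequality which shows that the position of the edge is not random.

## 1. Introduction

Fisher's *vicious walkers* [14] are independent random walkers on a lattice, conditioned never to occupy the same site at the same time. They model domain walls in wetting and melting, and the steps bordering a facet of a crystal. In the *watermelon configuration* the walkers start from neighbouring sites and return to them.

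For steps $\pm1$, two walkers cannot change their order without meeting, and so configurations are counted by determinants. This paper is about what survives when that property is lost. We work in continuous time.

**Definition.** Fix $R\ge1$ and rates $w(z)=w(-z)$, positive for $1\le|z|\le R$ and zero otherwise, normalised by $\sum z^2w(z)=1$. A *walker* on $\mathbb Z$ jumps by $z$ at rate $w(z)$. A *$p$-watermelon of length $2n$ with wall* consists of $p$ independent walkers on the time interval $[-n,n]$, conditioned as follows:

1. at the times $\pm n$ the set of their positions is $\{1,\dots,p\}$;
2. no two of them are ever on the same site;
3. none of them visits a site $\le0$.

We write $X_1(t)>\dots>X_p(t)$ for the occupied sites at time $t$, and call $X_i$ the $i$-th *branch*.

**Definition.** The *height* of the watermelon is $H_{n,p}=\max_tX_1(t)$.

For one Dyck path the average height was found by de Bruijn, Knuth and Rice [7]. Feierl [12] determined all moments and the limit law for any fixed number of lock step walkers with steps $\pm1$, and raised the question of large $p$. For Brownian excursions, Forrester, Majumdar and Schehr [15] predicted that the GOE Tracy–Widom law appears as $p\to\infty$, and Liechty [20] proved it. The Airy line ensemble [8] is known to be the edge limit of several determinantal families of walks [10]. More recently, edge limits have been found for alternating sign matrices and the six-vertex model [5, 18, 19], again with the help of exact formulae.

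The same behaviour is predicted without any solvability [13, 23]. For general steps it has been proved when the number of walkers grows slowly. Baik and Suidan [6] need a length that is superexponential in $p$. Denisov, FitzGerald and Wachtel [11] reach $p\le n^a$ with $a<3/50$, for walks conditioned to stay ordered and under a log-concavity type assumption. Aggarwal and Huang [2] characterised the Airy line ensemble up to a random affine shift. They asked whether variational principles on shrinking scales, as in [1], could be carried to the edge so as to prove universality.

We do this for every $w$ and for $p$ up to $n/(\log n)^A$, and we show that the shift is not random.

The proof may be summarised as follows. The top $k$ branches almost minimise Matytsin's action [22] for non-intersecting Brownian motions. The reason is that a dilute hard-core Bose gas has the energy of free fermions (compare [3]). An excess decay argument in the manner of De Giorgi then shows that the watermelon is parabolic near its summit, down to bounded $k$. The errors of this argument are much larger than the fluctuations, so it cannot locate the summit. For that we take two independent watermelons. If one lay higher than the other, moving a piece of a walker from the higher to the lower one would gain an exponentially large weight. The switching operation familiar from double dimers (see, e.g., [4]) shows that no such gain is possible.

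Section 2 contains the results and Section 3 the basic estimates. Section 4 determines the shape near the summit. The two theorems are proved in Sections 5 and 6.

Finally we fix some notation. We put $X_{p+1}=0$, $d_i=X_i-X_{i+1}$ and $[p]=\{1,\dots,p\}$. The *weight* of a collection of trajectories is their measure under the law of independent walkers. Positive constants $c,C$ may depend on $w$ and change from line to line. Rounding to integers is suppressed.

## 2. Main results

Let $(\mathcal A_i)_{i\ge1}$ be the stationary Airy line ensemble, and put
$$\mathcal B_i(t)=2^{-1/2}(\mathcal A_i(t)-t^2),\qquad \sigma=2^{-1/6}n^{1/2}p^{-1/6}.$$

**Theorem 1.** *There is an absolute constant $A$ with the following property. Let $w$ be as above, and let $n\to\infty$ with*
$$(\log n)^A\le p\le n/(\log n)^A. \tag{1}$$
*Then there are deterministic numbers $h_{n,p}=(2+o(1))\sqrt{np}$ such that*
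$$\Big(\sigma^{-1}\big(X_i(\sigma^2t)-h_{n,p}\big)\Big)_{i\ge1,\,t\in\mathbb R}\longrightarrow\mathcal B$$
*in distribution, uniformly on compact sets.*

**Theorem 2.** *Under the same assumptions, for every real $x$,*
$$\mathbb P\left\{\frac{H_{n,p}-h_{n,p}}{2^{-4/3}n^{1/2}p^{-1/6}}\le x\right\}\longrightarrow F_1(x),$$
*where $F_1$ is the GOE Tracy–Widom distribution function.*

**Remark 1.** The scale and the limit law are those found for Brownian excursions in [15, 20]. We define $h_{n,p}$ through the median of $H_{n,p}$ and compute only its leading term. Lower order terms are expected to depend on $w$.

**Remark 2.** The theorems do not cover $p$ proportional to $n$. The logarithms in (1) come from Lemmas 3 and 8. We do not treat lock step walkers.

## 3. Some estimates for vicious walkers

The energy per particle of free fermions at spacing $\gamma$, and its Legendre transform, are
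$$\Psi(\gamma)=\frac{\pi^2}{6\gamma^2},\qquad G(P)=\min_{\gamma>0}\big(\Psi(\gamma)+P\gamma\big)=\tfrac12(3\pi P)^{2/3}.$$
Let $-\mathcal H$ be the generator of $m$ walkers on $\mathbb Z$, killed when two of them meet. It is self-adjoint on $\ell^2(\{x_1>\dots>x_m\})$. We write $d_i=x_i-x_{i+1}$ here as well.

**Lemma 1.** *The following inequalities hold as quadratic forms.*

*(i) $\sum_{i<m}d_i^{-2}\le C\mathcal H$. If the walkers are also killed at the wall, $x_m^{-2}$ may be added on the left.*

*(ii) Let $M$ be a large integer, and let $P_1,\dots,P_{m-1}\in[0,M^{-13}]$ be piecewise constant in $i$, with $\nu$ pieces. Then*
$$\mathcal H+\sum P_id_i\ \ge\ (1-C/M)\sum G(P_i)-C\nu M\max G(P_i).$$

*Proof.* Extend functions symmetrically to $\mathbb Z^m$, by zero on the diagonals. Then $\mathcal H$ becomes the Dirichlet form of free walkers. For (i), keep only the steps $\pm1$ and apply the discrete Hardy inequality to each walker, with the others frozen.

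For (ii), first confine $M$ walkers to $\ell\ge M^5$ consecutive sites. We claim that the lowest eigenvalue satisfies
$$E_0\ge(1-C/M)\,M\Psi(\ell/M). \tag{2}$$
Put $t=\ell^2/M^3$; we may assume $E_0\le2/t$. The normalised ground state $f\ge0$ satisfies $f\le e^2\Pi_tf$, where $\Pi_t$ is the semigroup killed only when two given walkers $i,j$ meet. A walk started within $R$ of the origin avoids it up to time $t$ with probability $O(t^{-1/2})$. So the rows of $\Pi_t$ with $|x_i-x_j|\le R$ have sums $O(t^{-1/2})$. Splitting at time $t/2$ and using the local limit theorem, we see that the column sums over these rows are $O(t^{-1})$. Schur's test gives
$$\sum_{|x_i-x_j|\le R}f(x)^2\le Ct^{-3/2}.$$

Multiply $f$ by the sign of the permutation that orders $x$. This raises the Dirichlet form by at most $CM^2t^{-3/2}\le CM^2/\ell^2$. The new function is antisymmetric, so its one-particle momentum density has mass $M$ and is bounded by $\ell/2\pi$. The symbol $\sum w(z)(1-\cos z\vartheta)$ equals $\vartheta^2/2+O(\vartheta^4)$ and vanishes only at $0$. Filling the lowest momenta gives (2).

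Next, localise $x_1$ and $x_M$ by smooth quadratic partitions of unity of mesh $P^{-1/3}$. Only boundedly many jumps change these two coordinates. Hence the IMS localisation error is $O(P^{2/3})$, and so is the oscillation of $P(x_1-x_M)$ on each piece. For $\ell<M^5$, monotonicity in $\ell$ gives $E_0\ge M^{-7}\ge MG(P)$. Together with (2) we obtain, for $M$ walkers,
$$\mathcal H+P(x_1-x_M)\ge(1-C/M)\,MG(P). \tag{3}$$

Finally, cut the $m$ walkers into bundles of $M$ consecutive ones. A jump across the cut between $j$ and $j+1$ starts and ends in a state with $d_j\le R$. So $\mathcal H$ is at least the sum of the operators of the bundles, minus $C\sum_{\text{cuts}}\mathbf 1\{d_j\le R\}$. On average over the $M$ positions of the cuts, this error is at most $C\mathcal H/M$, by (i). Now apply (3) to each full bundle on which $P_i$ is constant. ∎

**Lemma 2.** *(i) Let $x_0,x_1\in\mathbb Z$ and $v=(x_1-x_0)/\tau$, with $|v|\le1$. Consider the open tube around the segment from $(0,x_0)$ to $(\tau,x_1)$ whose radius varies linearly between $r\ge1/2$ at one end and $r'\ge\max(r,1)$ at the other. If $\tau\ge r^2$, the trajectories from $x_0$ to $x_1$ inside the tube have weight at least*
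$$r^{-1}\exp(-\tau v^2/2-C\tau/r^2).$$

*(ii) Let $M$ be large, $g\ge M^{100}$, $gM^{-1/2}\le\gamma\le gM^{1/2}$, $|v|\le M^{1/2}/g$ and $M^{10}\le\tau/g^2\le2M^{10}$. Start $M'\le M$ walkers within $2g/M^2$ of the points $x+i\gamma$, $1\le i\le M'$. With probability at least*
$$\exp\big(-\tau\,[\,M'v^2/2+(M'+C)\Psi(\gamma)\,]\big)$$
*they keep their strict order, stay in $x+vt+(\frac34\gamma,(M'+\frac14)\gamma)$, and end within $g/M^2$ of $x+v\tau+i\gamma$.*

*Proof.* (i) Suppose that $r$ exceeds a large constant. Tilt the rates exponentially so that the drift is $v$. This multiplies the weight of all trajectories from $x_0$ to $x_1$ by the same factor, which is at most $e^{\tau v^2/2}$ because $\sum w(z)(e^{\lambda z}-1)\ge\lambda^2/2$. Cut the time into pieces of length between $r^2$ and $2r^2$. By the local limit theorem and the invariance principle for bridges, the tilted walker crosses a piece inside the tube, between any two sites within $r/2$ of the axis, with probability at least $c/r$. Now sum over the intermediate sites.

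If $r$ is bounded, follow the integer nearest to the axis. The $j$-th jump, counted from the narrow end, may occur anywhere in a time window of length $c\min(1,j/(\tau v^2))$. The resulting weight is at least $e^{-C\tau}$.

(ii) Consider Brownian motions instead. Require mutual distances above $\gamma/(10M)$, keep the same distance from the sides, and halve the final tolerance. Removing the drift costs $M'v^2\tau/2+O(1)$. After subtracting the required distances, we have non-intersecting motions in an interval of length $\ell\ge(M'-\frac34)\gamma$.

Expand the Karlin–McGregor kernel in determinants of sines. The lowest eigenvalue is $\pi^2\sum_{j\le M'}j^2/(2\ell^2)\le(M'+C)\Psi(\gamma)$. Its eigenfunction is a Vandermonde product, and is at least $\ell^{-M'/2}e^{-CM^3}$ at the relevant points. The other terms are negligible since $\tau/\ell^2\ge M^7$. As $\tau\Psi(\gamma)\ge M^9$, the stated bound follows for Brownian motions.

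This bound is at least $e^{-CM^{12}}$. The Komlós–Major–Tusnády coupling [17] keeps each walker within $g/(4M^2)$ of a Brownian motion, except with probability $e^{-cg/M^2}$, which is much smaller. ∎

We now describe switching. A *family* is a finite collection of trajectories on the positive integers, with prescribed points of birth and death, no two of which ever share a site. Superimpose a red and a blue family. Almost surely no two jumps are simultaneous.

Delete every stretch of time during which a red and a blue walker sit on the same site. Join the two pieces that end where such a stretch begins, and join the two that begin where it ends. We call the resulting components *strands*. They are oriented consistently by running red pieces forwards and blue pieces backwards. Exchanging the colours on one strand gives two families again, and preserves the product of their weights.

Let $Z(U,V)$ be the weight of the families that lead from the set $U$ at time $-n$ to the set $V$ at time $n$. Put $Z_j=Z([j],[j])$.

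**Lemma 3.** *We have $Z_j\ge e^{-Cp^2\log n}$ for $p\le j\le2p$. With probability tending to one,*
$$X_1(t)\le C\sqrt{p(n-|t|)\log n}+Cp\log n\qquad\text{for all }t.$$

*Proof.* By Lemma 2(i), walkers at $\gamma,2\gamma,\dots,j\gamma$ can double their spacing in time $j\gamma^2$, with weight at least $\gamma^{-j}e^{-Cj^2}$. Do this until $j\gamma^2$ is of order $n$, wait, and return in the same way. This proves the first claim. In particular $Z_j/Z_{j+1}\le e^{Cp\log n}$ for some $j\in[p,2p)$.

Let $a,b\in[p]$. Superimpose a red family counted by $Z_{j+1}$ and a blue one from $[p]\setminus a$ to $[p]\setminus b$. The strand starting at $a$ ends at time $n$, at some site $b'$. Switching it gives
$$Z([p]\setminus a,[p]\setminus b)\,Z_{j+1}\le\sum_{b'}Z\big([p],([p]\setminus b)\cup b'\big)\,Z\big([j+1]\setminus a,[j+1]\setminus b'\big).$$
Each set on the right can be reached from the packed set of the same size by at most $2p$ unit jumps. This can be done in one unit of time with weight at least $e^{-Cp\log n}$. Moreover $Z_j$ decreases in $n$, by the spectral theorem. So the right side is at most $e^{Cp\log n}Z_pZ_j$, and
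$$Z([p]\setminus a,[p]\setminus b)\le e^{Cp\log n}Z_p.$$
The probability that some walker follows a trajectory in a given set is therefore at most $e^{Cp\log n}$ times the free weight of that set. Bernstein's inequality, applied from both ends, completes the proof. ∎

Let $u=(s,x)$ and $v=(t,y)$ with $-n<s<t<n$. Let $Z_pA^+(u,v)$ be the weight of the families with the births and deaths of a watermelon, an additional birth at $u$ and an additional death at $v$. Define $A^-(u,v)$ likewise, with a death at $u$ and a birth at $v$. In both cases we require all other walkers to be below $x$ at time $s$ and below $y$ at time $t$.

**Lemma 4.** *For fixed $s<t$ we have*
$$\sum_{x,y}A^+(u,v)A^-(u,v)\le1.$$
*More precisely, the pairs counted on the left inject into pairs of watermelons, preserving the weight and the uncoloured superposition.*

*Proof.* Colour the first family red. The strand starting with the red birth at $u$ must end at $v$. After switching it, the two loose ends at $u$ have the same colour, and so do those at $v$. Joining them gives two watermelons. From these we recover $x$ and $y$ as the highest occupied sites at times $s$ and $t$. Then we cut there and switch back. ∎

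## 4. The shape of a watermelon near its summit

For $1\le k\le p$ put
$$T=n(k/p)^{1/3},\qquad g=\sqrt{T/k},\qquad W=kg.$$
Working *at scale $k$* means measuring time in units of $T$ and height in units of $W$, and writing $X(y,t)=X_{\lceil ky\rceil}(t)$. Only the gaps $d_i$, whose typical size is $g$, remain in lattice units. Let $t_{\max}$ be the first time at which $X_1=H_{n,p}$. The goal of this section is the following.

**Proposition 1.** *We have $H_{n,p}/\sqrt{np}\to2$ in probability. There are a constant $\theta\in(0,1)$ and numbers $k_0=k_0(n)\to\infty$ with the following property. For each $\varepsilon>0$ there is $k_1$ such that for large $n$, with probability at least $1-\varepsilon$, at every scale $k=p\theta^{3j}\in[k_1,k_0]$,*
$$\begin{aligned}|X_1(t)-H_{n,p}+(t-t_{\max})^2|&\le\varepsilon&&\text{for }|t-t_{\max}|\le3,\\ X_1(t)&\le H_{n,p}-8&&\text{for }|t-t_{\max}|\ge3.\end{aligned} \tag{4}$$

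To each scale we attach a large parameter $S$, and put
$$\delta=S^{-10000},\qquad J=\delta^{-10},\qquad M=J^{100},\qquad\tau_0=S^{-50}/k.$$
We always assume $\min(k,g)\ge M^{100}$ and $S\ge(\log k)^4$, and at scale $p$ also $S\ge(\log n)^4$. These powers are far from optimal.

### 4.1. Rectangles

A *rectangle* $\rho=(m,a,b)$, with $S^{50}\le m\le\min(2k,p)$ and $1\le b-a\le10$, consists of the top $m$ branches on $(a,b)$. The rest of the configuration is its *outside*, and $f=X_{m+1}$ is its *floor*. We write $\langle\cdot\rangle$ for the average over $i\le m$, or over $0<y\le m/k$.

Let $N_i$ count the jumps in $(a,b)$ that change $X_i$ or $X_{i+1}$ and occur when $d_i\le2R$. We put $N_p=0$. Let $\omega_i$ be the largest oscillation of $X_i$ on a subinterval of $[a,b]$ of length $1/J$.

Given the outside, the upper group of $m$ walkers evolves by $-\mathcal H$, killed at the floor, with one modification. A walker that jumps from one group to the other changes the floor, and acts on the lower group like a single jump of length at most $R$. Such a jump has positive rate. Hence, at each jump of the floor, the upper group may make one of boundedly many simultaneous moves, each of bounded relative weight. These *exchanges* start and end with $d_m\le R$.

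Let $Z_\rho$ be the total weight of the fillings of $\rho$, in this normalisation. The *cost* of $\rho$ is
$$\mathcal C=-(mk)^{-1}\log(g^mZ_\rho).$$

We call $\rho$ *good* if the following hold.

- **(G1)** Either $k=p$, or $\sup_{t\notin(a,b)}X_1<\sup_{[a,b]}f$.
- **(G2)** At $t_0=a$ and $t_0=b$ we have $\langle(g/d_i)^2\rangle\le S^{40}$. If $m<p$, then also $d_m(t_0)\ge S^{-20}g$, and $|f(t)-f(t_0)|\le S^{-21}/k+S^{30}|t-t_0|$ on $[a,b]$.
- **(G3)** The values of $X_1,\dots,X_{m+1}$ on $[a,b]$ lie in an interval of length $S$. Moreover $\langle\omega_i\rangle\le\delta^3$ and $\omega_{m+1}\le\delta^3$.
- **(G4)** $N_m\le S^{40}k$, and none of these jumps occurs within $\tau_0$ of $a$ or $b$.

We call $\rho$ *regular* if the following hold on $[a+\tau_0,b-\tau_0]$.

- **(R1)** $\sum_{i<m}\big(\int(g/d_i)^2dt+N_i/k\big)\le CS^{31}m$. For $m=p$ the term $i=p$ is included.
- **(R2)** $\langle\omega_i\rangle\le\delta^4$.
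- **(R3)** The oscillation of $X_i$, averaged over $i\le m$ and over consecutive time cells of length $\tau_0$, is at most $CS^{-25}/k$.

For a function $x(y,t)$ on $(0,m/k]\times[a,b]$, non-increasing in $y$, define its kinetic energy and its action by
$$K(x)=\int_a^b\langle x_t^2/2\rangle\,dt,\qquad I(x)=K(x)+\int_a^b\langle\Psi(-x_y)\rangle\,dt.$$
We call $x$ *admissible* if $K(x)\le S^{40}$, $|x-f(a)|\le3S$, $x\ge f-C\delta$, and $\langle|x-X|\rangle\le C\delta$ at the times $a$ and $b$.

**Lemma 5.** *A good rectangle has $\mathcal C\le CS^{31}$. Moreover, let $x$ be admissible.*

*(i) Suppose that $x$ depends on $y$ only through $\lceil ky\rceil$. If $\sqrt\delta\le\lambda\le S^{-200}$ and $m\le\lambda^2k$, then $\mathcal C\le K(x)+S^{51}\sqrt\lambda$.*

*(ii) Suppose that $m\ge k/4$, that $I(x)\le S^{40}$, and that $\langle\Psi(-x_y)\rangle$ has mean at most $S^{41}$ over the first and over the last $3\sqrt\delta$ units of time. Then $\mathcal C\le I(x)+S^{-2000}$.*

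*Proof.* We count only fillings without exchanges that follow a skeleton $x_1>\dots>x_m$ lying above the floor. Between consecutive applications of Lemma 2, we sum over the sites within $g/M^2$ of the skeleton. Each prefactor $1/r$ of Lemma 2(i) then costs at most $3\log M$, which is negligible in total. The last one, which is not summed, is at least $1/g$. This accounts for the factor $g^m$ in $\mathcal C$.

In an initial layer $[a,a']$, of duration between $\lambda$ and $2\lambda$, the skeleton joins $X_i(a)$ to $x_i(a')$ by straight lines. The radius of the $i$-th tube starts at half the minimum of $g$ and the adjacent gaps, and ends at a quarter of the corresponding minimum. These tubes are disjoint. Apart from its kinetic energy, the layer contributes to $\mathcal C$ at most $C\lambda$ times the sum of the values of $1+\langle(g/\text{gap})^2\rangle$ at its two ends. The final layer is treated in the same way.

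For the first claim take $\lambda=S^{-29}$, and $x_i=f(a)+10S+(m-i)/k$ between the layers. The tubes avoid the floor by (G2) and (G3). The dominant cost is the kinetic energy $CS^2/\lambda$.

For (i), interpolate $x$ linearly in time with mesh $1/J$, and add $5S^{30}\lambda+\lambda^{-1/2}(m-i)/k$. Between the layers use tubes of radius $g\lambda^{-1/2}/4$. They cost their kinetic energy plus $C\lambda$.

For (ii), put $\lambda=\sqrt\delta$. Mollify $x$ in both variables at scale $1/J$, stretch the result back to the whole rectangle, and add $5S^{30}\lambda+\delta(m/k-y)$. By convexity the action grows at most by a factor $1+C/J$. The first and second derivatives are $O(SJ)$ and $O(SJ^2)$. Choose $a'$ so that $\langle\Psi(-x_y)\rangle\le CS^{41}$ there, and likewise at the other end. On $M$ consecutive branches and a time interval of length $2M^{10}/k$, the skeleton is affine up to $o(g/M^2)$ lattice units. So Lemma 2(ii) applies to these bundles. The part between the layers costs its action plus $O(\delta)$.

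In both cases the lift $5S^{30}\lambda$ keeps all walkers above the floor, by (G2) and (G3). The non-kinetic cost of the layers is at most $C\lambda S^{41}$. The increment of a straight line across a layer differs from that of the interpolated or mollified $x$ by an error $e$ with $\langle e^2\rangle\le CS^{60}\lambda^2$. By Cauchy–Schwarz this raises the kinetic energy by at most $CS^{50}\sqrt\lambda$. ∎

Let $\tilde X$ be the linear interpolation of $X$ in time, with mesh $1/J$, on $[a+\tau_0,b-\tau_0]$. We extend it to $[a,b]$ by constants.

**Lemma 6.** *Fix $\rho$ and condition on its outside. With probability at least $1-e^{-\sqrt k}$, either $\rho$ is not good or all of the following hold.*

*(i) $\rho$ is regular.*

*(ii) $K(\tilde X)+c\langle N_i\rangle/k\le\mathcal C+CN_m/(mk)+\delta$, where on the left the jumps are counted in $[a+\tau_0,b-\tau_0]$.*

*(iii) If $m\ge k/4$, there is a Lipschitz function $\bar x$, decreasing in $y$, with*
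$$I(\bar x)\le\mathcal C+\delta,\qquad\sup_t\langle|\bar x-X|\rangle\le C\delta^3.$$
*Each value of $\bar x$ is within $C\delta^3$ of an average of values of $X$ at distance at most $C/J$.*

*At scale $p$, the whole watermelon $(p,-1,1)$ is regular with probability tending to one.*

*Proof.* Multiply the weight of a filling by $e^{-C_0N_m}$. For large $C_0$, the operator acting at a jump of the floor then has row and column sums at most $1$. This remains true under the tilts used below. Under (G4) there is no exchange in the first and last $\tau_0$ units of time. The transition weights there have row and column sums at most $1$, and are bounded by $m!\,(C/\sqrt{\tau_0T})^m\le g^{-m}k^{Cm}$.

Let $F$ be a functional of the filling on $[a+\tau_0,b-\tau_0]$. Suppose that the evolution operator weighted by $e^F$ has norm at most $e^\alpha$ on $\ell^2$ or on $\ell^\infty$. Then
$$\mathbb E\big[e^{F-C_0N_m};\,\text{(G4)}\,\big|\,\text{outside}\big]\le\exp(\alpha+mk\,\mathcal C+Cm\log k). \tag{5}$$
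All claims follow from (5) and Markov's inequality, for suitable $F$.

In lattice units, take
$$F=\sum_i\int v_i\,dX_i+\kappa\sum_{i<m}N_i+\int V\,dt,$$
where the $v_i$ are deterministic and piecewise constant, $V$ is a function of the current state, and $|v_i|,\kappa\le\eta\le1$. The symmetric part of the weighted generator is at most
$$-(1-C\eta)\mathcal H+\sum_i(v_i^2/2+Cv_i^4)+V. \tag{6}$$
Indeed, symmetrising a jump of an isolated walker multiplies its rate by $\cosh(v_iz)$. Every other rate changes by $O(\eta)$ and connects states with a nearby gap at most $3R$. Lemma 1(i) bounds their contribution.

*Proof of (ii) and (R1).* Take $\kappa=c$ and $V=c\sum d_i^{-2}$, with $c$ small. Then (6) is at most $\sum(v_i^2/2+Cv_i^4)$. On each cell of the mesh let $gv_i$ range over the multiples of $1/J$ that are bounded by $CSJ$. There are $e^{o(\delta mk)}$ choices, and by (G3) one of them approximates the slopes of $\tilde X$. This gives (ii). The choice $v=0$ gives (R1), since $\mathcal C\le CS^{31}$.

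*Proof of (R2) and (R3).* Drive the walker of rank $i$ by a free walker $\xi_i$, these being independent. Then $X_i-\xi_i$ has total variation at most $C(N_{i-1}+N_i)$ lattice units, which is negligible by (R1). Now $\mathbb E\exp(k\sqrt J\,\omega(\xi_i))\le e^{Ck}$. Also, the oscillation of $\xi_i$ on a cell of length $\tau_0$, divided by $S^{-25}/k$, has a bounded exponential moment. Apply (5) on $\ell^\infty$ to the sums of these quantities.

Only (G4) and $\mathcal C\le CS^{31}$ were used for regularity. So the last claim of the lemma follows from Lemma 3.

*Proof of (iii).* Divide the indices into blocks of size $k/J$ and the time into cells of length $1/J$. Take $\kappa=0$ and $V=\sum(G(P_i)-P_id_i)$, with $v$ and $P$ constant on each product of a block and a cell. Let $gv$ range as before, and let $g^3P$ range over the multiples of $1/J$ in $[0,C\delta^{-9}]$. By (6) and Lemma 1(ii), we may take $\alpha=\sum\int v_i^2/2+o(\delta mk)$.

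Let $x^\circ$ be the moving average of $X$ over one block and one cell, interpolated linearly in $y$. The mean velocity and the mean gap on such a product are $x_t^\circ$ and $-x_y^\circ$ at its corner. Recall that $\Psi(\gamma)=\max_P(G(P)-P\gamma)$. So, up to $o(\delta mk)$, the maximum of $F-\alpha$ over our choices is at least $k^2$ times a Riemann sum of
$$(x_t^\circ)^2/2+\Psi(\delta^3-x_y^\circ).$$
By Jensen's inequality we may average the exponent over all translates of the grid, which turns the sum into an integral. Take $\bar x=x^\circ+\delta^3(m/k-y)$, stretched to the whole rectangle. ∎

We call a good rectangle *typical* if (i)–(iii) hold. Measure sets of rectangles by counting $m$ and using Lebesgue measure for $(a,b)$. Condition (G1) depends only on the outside, and for $k<p$ it forces $t_{\max}\in(a,b)$. So the rectangles satisfying it always have measure at most $Ck$. By Fubini's theorem and Markov's inequality, the event
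$$\Omega_k=\{\text{the good rectangles that are not typical have measure}<1/k\}$$
has probability at least $1-Ck^2e^{-\sqrt k}$. In the rest of this section we work on these events. All rectangles will be selected from sets of measure much larger than $1/k$, so they can be taken typical.

**Lemma 7.** *Let $(m,a,b)$ be regular. Fix an interval of at least $m/S$ indices in $[m/S,m)$, and two intervals of length at least $1/S$ in $[a+\tau_0,b-\tau_0]$. Then nine tenths of the triples $(m',a',b')$ from these ranges satisfy (G2), (G4), the bounds on $\omega$ in (G3), and $N_{m'}\le CS\langle N_i\rangle$.*

*This also holds when $(m',a',b')$ is viewed at a scale whose $k$ and $S$ differ from the given ones by bounded factors. If $m=p$ we may instead take $m'=p$, and require in addition that $\langle(g/d_i)^2\rangle$ has mean at most $S^{40}$ over the first and over the last $4\sqrt\delta$ units of time.*

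*Proof.* By Markov's inequality, (R1) and (R2) give the following bounds outside an arbitrarily small fixed proportion of triples: $CS^{33}$ for all the quantities involving $(g/d)^2$, $CS^{32}k$ for $N_{m'}$, and $CS\delta^4$ for those involving $\omega$. The jumps counted by $N_{m'}$ exclude a set of times of measure at most $CS^{32}k\tau_0=CS^{-18}$.

By (R3), the new floor has mean cell oscillation at most $CS^{-24}/k$. The Hardy–Littlewood maximal inequality then gives
$$|f(t)-f(t_0)|\le CS^{-23}k^{-1}\big(1+|t-t_0|/\tau_0\big)$$
for all $t$, and all $t_0$ outside a set of measure $1/(100S)$. Every bound has at least one power of $S$ to spare, which absorbs a change of scale. ∎

The action hardly notices a few stray branches at the top. The next lemma excludes them.

**Lemma 8.** *Let $(m,a,b)$ be regular, with $m\ge k/4$ and $b-a\ge3/2$, and with all its heights in an interval of length $S$. Put $U=[a+S^{-1/2},b-S^{-1/2}]$, and assume that $k=p$ or $\sup_{t\notin U}X_1<\sup_UX_m$. Let $\ell$ be an affine function with slope bounded by $S$, such that $X_1\le\ell$ on $[a,b]\setminus U$, and $X_i\le\ell$ on $[a,b]$ for $i\ge S^{-402}k$. Then $X_1\le\ell+S^{-20}$ on $[a,b]$.*

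*Proof.* Lemma 7 gives a nested chain of typical rectangles $\rho_j=(m_j,a_j,b_j)$, with $m_j/S\le m_{j+1}\le2m_j/S$, whose ends move inwards by at most $2/S$ at each step. There are at most $\log k$ steps, so all the time intervals contain a neighbourhood of $U$, and (G1) holds.

The first rectangle with $m_j\le S^{-400}k$ has its floor below $\ell_j=\ell+\delta$. Suppose, generally, that the floor of $\rho_j$ lies below a line $\ell_j\ge\ell+\delta$ parallel to $\ell$. Then $\min(\tilde X,\ell_j)$ is admissible. Since $(\tilde X-\ell_j)_+$ vanishes at both ends,
$$K\big((\tilde X-\ell_j)_+\big)=K(\tilde X)-K\big(\min(\tilde X,\ell_j)\big).$$
Lemmas 5(i) and 6(ii) therefore give
$$K\big((\tilde X-\ell_j)_+\big)+c\langle N_i\rangle/k\le S^{51}\sqrt\lambda+CN_{m_j}/(m_jk)+\delta. \tag{7}$$

Take $\lambda=S^{-200}$. As long as $m_j\ge S^{100}$, the right side is at most $2S^{-49}$. Hence $\langle\sup_t(X_i-\ell_j)_+\rangle\le CS^{-24}$. The branches are ordered, so the next floor lies below $\ell_{j+1}=\ell_j+S^{-22}$.

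Stop at the first $j$ with $m_j\le S^{101}$, and now take $\lambda=\sqrt\delta$ in (7). We get $\langle N_i\rangle\le CS^{-60}k$, and so we can choose $\rho_{j+1}$ with $N_{m_{j+1}}\le CS^{-59}k$. Apply (7) to $\rho_{j+1}$ and multiply by $m_{j+1}$. The single branch $(\tilde X_1-\ell_{j+1})_+$ then has kinetic energy at most $CS^{-59}$. Since $\omega_1\le m_{j+1}\delta^3$, we obtain $X_1\le\ell_{j+1}+S^{-22}\le\ell+S^{-20}$. ∎

### 4.2. The excess

Put $\Phi(\gamma,P)=\Psi(\gamma)+P\gamma-G(P)\ge0$. A *calibration* is a pair of functions $v$ and $P>0$ with $v_t+P_y=0$ and $P(0+,t)=0$. The *excess* of $x$ on a set $D$ is
$$\mathcal E_{v,P}(x;D)=\iint_D\Big(\tfrac12(x_t-v)^2+\Phi(-x_y,P)\Big)dy\,dt.$$
For $D=(0,y_0]\times[a,b]$, integration by parts gives
$$\mathcal E_{v,P}(x;D)=\iint_D\Big(\tfrac12x_t^2+\Psi(-x_y)\Big)-\Big[\int vx\,dy\Big]_a^b-\int(Px)(y_0,t)\,dt+\text{const}. \tag{8}$$
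Let $\gamma_P=(\pi^2/3P)^{1/3}$ be the zero of $\Phi(\cdot,P)$. Homogeneity gives the elementary bounds
$$\begin{aligned}\Phi\big((1+s)\gamma_P,P\big)&\ge cP^{2/3}\min(s^2,|s|),\\ \Phi(\gamma,P')&\le C\Phi(\gamma,P)+CP^{2/3}(P'/P-1)^2\qquad(\tfrac12\le P'/P\le2).\end{aligned} \tag{9}$$

We use two kinds of profiles. The *parabolic profiles* are
$$Q(y,t)=h-\tfrac q2(t-t_*)^2-\tfrac32(\pi^2/3q)^{1/3}y^{2/3},\qquad1.9\le q\le2.1.$$
The *global profile* is
$$Q^*(y,t)=\sqrt{1-t^2}\,\phi(y),\qquad\text{where}\quad y=\frac1\pi\int_{\phi(y)}^2\sqrt{4-s^2}\,ds.$$
For each of them, $v=Q_t$ and $P=-\Psi'(-Q_y)$ form a calibration, and we write $\mathcal E_Q$ for the excess. For a parabolic profile $P=qy$.

**Lemma 9.** *Let $\mu=\min(p,\sqrt{n/p})$. There is an absolute $c_1>0$ such that, at scale $p$ and with probability tending to one, the following hold. We have $X_1\le1.8$ for $|t|\ge1/2$. On $(0,1/2]\times[-1/2,1/2]$ there is a Lipschitz function $\bar x$, decreasing in $y$, for which $\mathcal E_{Q^*}(\bar x)$, $\sup|X-Q^*|$ and $\sup|\bar x-Q^*|$ are at most $\mu^{-c_1}$.*

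*Proof.* Let $S$ be a small power of $\mu$, as (1) permits, and put $\eta=S^{-1/4}$. By Lemmas 3, 6 and 7 there is a typical rectangle $(p,a,b)$ with ends within $2/S$ of $\pm1$. Let $\bar x$ be given by Lemma 6(iii). Near $a$ and $b$, both $\bar x$ and $Q^*$ lie in $[0,\eta]$.

Let $\chi(t)$ be a smooth cutoff, equal to $1$ on $[-\frac12,\frac12]$ and to $0$ outside $[-\frac34,\frac34]$. Put
$$Q^\pm=Q^*\pm\eta\big(1-2\chi(t)(1-y)\big).$$
These functions have excess $O(\eta^2)$. Both $\min(\bar x,Q^+)$ and $\max(\bar x,Q^-)$ agree with $\bar x$ near the ends. They satisfy the hypotheses of Lemma 5(ii), by the last part of Lemma 7 and convexity. So their actions are at least $I(\bar x)-2S^{-2000}$.

In (8), the term at $y=1$ has a favourable sign for the first function and is unchanged for the second. Therefore $\bar x$ has excess $O(\eta^2)$ on $\{\bar x>Q^+\}\cup\{\bar x<Q^-\}$. This set contains $(0,\frac12)\times[-\frac12,\frac12]$.

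Integrating the time derivatives of $(\bar x-Q^+)_+$ and $(Q^--\bar x)_+$ gives $\int\sup_t|\bar x-Q^*|^2dy\le C\eta^2$. By monotonicity in $y$, it follows that $|X-Q^*|\le C\sqrt\eta$ for $3\eta\le y\le3/4$ and $a\le t\le b$.

Finally apply Lemma 8 to the whole watermelon, with $S$ replaced by $(3\eta)^{-1/402}$. For $\ell$ take the tangents to $Q^*(0,\cdot)+C\sqrt\eta$ at the times $|t|\le0.6$. Near the ends, the hypothesis holds by Lemma 3. This gives the upper bounds for the top branches, and the lower bounds follow from the ordering. ∎

We next linearise around a parabolic profile. Put $\gamma_Q=-Q_y$ and $\alpha(y)=\Psi''(\gamma_Q)$, a multiple of $y^{4/3}$. In the variable $r=\int_0^y\alpha^{-1/2}$, the energy $\iint(\varphi_t^2+\alpha\varphi_y^2)\,dy\,dt$ is a multiple of $\iint(\varphi_t^2+\varphi_r^2)\,r^2dr\,dt$. So we regard functions of $(y,t)$ as functions on $\mathbb R^3\times\mathbb R$ that are radial in the first factor. The words *smooth* and *harmonic* refer to this picture. For smooth $\varphi$ we have $\varphi_y=O(\gamma_Q)$. If $\varphi$ is harmonic and $E$ is small, then
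$$v=Q_t+\sqrt E\,\varphi_t,\qquad P=qy+\sqrt E\,\alpha\varphi_y \tag{10}$$
is a calibration. The following interpolation is in the spirit of Luckhaus [21].

**Lemma 10.** *There is an absolute $C$ such that for every $\kappa>0$ there is $\varepsilon>0$ with the following property. Let $Q$ be parabolic with $t_*=0$. Let $D_0=(0,y_0]\times[t_0,t_1]$, with $y_0\in[\frac12,\frac34]$ and $-t_0,t_1\in[2,3]$. Let $\bar x$ be Lipschitz and decreasing in $y$, with $|\bar x-Q|\le\varepsilon$. Suppose that for some $E\le\varepsilon$,*
$$\int(\bar x_t-Q_t)^2(y_0,t)\,dt\le1000E,\qquad\int\Phi\big(-\bar x_y(y,t_j),qy\big)\,dy\le1000E\quad(j=0,1).$$
*Then there are a function $x$, decreasing in $y$ and equal to $\bar x$ on these three sides, and a harmonic $\varphi$ of energy at most $C$, such that the calibration (10) gives $\mathcal E_{v,P}(x;D_0)\le\kappa E$. Moreover $|x-Q|$, $|v|$, $P$ and $\sup_t\int\Psi(-x_y)\,dy$ are at most $C$.*

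*Proof.* It suffices to obtain the bound $C\kappa E$ along a subsequence of any sequence of data with $\varepsilon\to0$. We may assume that $q,y_0,t_0,t_1$ converge. After changing $h$, we may assume that $u=\bar x-Q$ vanishes at $(y_0,t_0)$ and that $|u|\le2\varepsilon$.

*The boundary values.* On the side $y=y_0$, the functions $u/\sqrt E$ are bounded in $H^1$. On the side $t=t_j$ write $-\bar x_y=\gamma_j=(1+s_j)\gamma_Q$, and call $y$ *bad* if $|s_j|>\frac12$. By (9), the good points contribute $O(E)$ to $\int\alpha u_y^2$, and the bad points contribute $O(E)$ to $\int y|u_y|$. Hence
$$|u(y,t_j)|\le C\sqrt E\,y^{-1/6}+\min(2\varepsilon,CE/y).$$
The last term has squared $L^2$ norm $O(\varepsilon E)$. Along a subsequence, therefore, $u/\sqrt E$ converges on the three sides, in $L^2$ and uniformly away from $y=0$. The limit $\beta$ has $H^1$ norm at most $C$ on the boundary of the limiting cylinder in $\mathbb R^4$.

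Let $\varphi_0$ be the harmonic extension of $\beta$. A slight dilation of $\varphi_0$ gives a function $\varphi$ that is harmonic near the closed cylinder and within $\kappa$ of $\varphi_0$ in $H^1$. Choose also a smooth radial $\psi$ within $\kappa$ of $\varphi_0$ in $H^1$, whose boundary values are within $\kappa$ of $\beta$ in $H^1$ of the boundary. To get $\psi$, smooth $\beta$ on the three sides, extend by interpolating linearly in $t$ and correcting by a function of $t$ alone, and add a smooth function of compact support.

*The competitor.* Put $e=u-\sqrt E\psi$. Let $\chi_j(t)$ decrease linearly from $1$ at $t_j$ to $0$ at distance $\kappa$, and put $e_*(t)=e(y_0,t)-\sum_j\chi_j(t)e(y_0,t_j)$. Let $\zeta(y)$ increase from $0$ to $1$, with slope $1/\kappa$ on a subset of $[y_0-2\kappa,y_0]$ that contains no bad points and slope $0$ elsewhere. Define
$$x=Q+\sqrt E\,\psi+\sum_j\chi_j(t)\,e(y,t_j)+\zeta(y)\,e_*(t).$$
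This has the required boundary values. Eventually $\|e(\cdot,t_j)\|_2$ and $\|e_*\|_\infty$ are $O(\kappa\sqrt E)$, while $\|e_*'\|_2=O(\sqrt E)$. So the kinetic part of the excess is $O(\kappa E)$.

In the half of $D_0$ next to $t_j$ we have
$$-x_y=\chi_j\gamma_j+(1-\chi_j)(1+o(1))\gamma_Q-\zeta'e_*.$$
The last term is $O(\sqrt E)$ and vanishes at bad points. Thus $x$ decreases in $y$, and convexity bounds $\int\Psi(-x_y)\,dy$.

Where $y$ is bad and $\chi_j>0$, convexity and (9) give $\Phi(-x_y,P)\le C\Phi(\gamma_j,qy)$. This contributes $O(\kappa E)$. Elsewhere $\Phi(-x_y,P)\le C\alpha\,(x_y+\gamma_P)^2$, and
$$x_y+\gamma_P=\sqrt E(\psi-\varphi)_y+\chi_je_y(y,t_j)+\zeta'e_*+o(\sqrt E)\,\gamma_Q.$$
Each of these terms contributes $O(\kappa E)$. ∎

### 4.3. The iteration

From now on let $S=\min(k,g)^{c_2}$, where $c_2$ is a sufficiently small absolute constant, and let $E=S^{-1000}$. We call the scale $k$ *flat* if there are a parabolic profile $Q$ and a Lipschitz function $\bar x$ on $D=(0,1]\times[t_*-4,t_*+4]$, decreasing in $y$, such that:

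- **(F1)** $\mathcal E_Q(\bar x;D)\le E$ and $\sup_t\int_0^1|\bar x-X|\,dy\le\delta^2$.
- **(F2)** $|X-Q|\le1/S$ and $|\bar x-Q|\le1/S$ on $D$, and $X_1\le h-15$ for $|t-t_*|\ge4$.
- **(F3)** $D$ is contained in a regular rectangle.

**Lemma 11.** *There is a small constant $\theta>0$ with the following property. Suppose that $S$ is large, that the scale $k$ is flat with $|q-2|\le0.05$, and that $\Omega_k\cap\Omega_{\theta^3k}$ holds. Then the scale $\theta^3k$ is flat, with $|q'-q|\le C\sqrt E$.*

*Proof.* Translate time so that $t_*=0$. By (F1) and monotonicity,
$$X(y+\delta,t)-\delta\le\bar x(y,t)\le X(y-\delta,t)+\delta. \tag{11}$$
By Markov's inequality and Lemma 7, we can choose $y_0,t_0,t_1$ as in Lemma 10 such that
$$\int\big(\bar x(y_0,t)-\bar x(y_0+2\delta,t)\big)\,dt\le C\delta \tag{12}$$
and such that $\rho=(\lceil k(y_0+\delta)\rceil,t_0,t_1)$ is typical. Here (G1) and the bound on the heights follow from (F2).

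*Decay of the excess.* Take $x$ from Lemma 10, with $\kappa=\theta^8$, and extend it beyond $y_0$ with slope $-1$ in $y$. By (11) it satisfies the hypotheses of Lemma 5(ii). Lemma 6(iii) then gives a new function $\bar x'$ with $I(\bar x')\le I(x)+2S^{-2000}$.

The boundary terms in (8) contribute at most $C\delta$ to the difference of the excesses. At $t_0$ and $t_1$ this holds because both functions are close to $X$. At $y_0$ it follows from (12), since (11) for both functions gives $\bar x'(y_0,t)\ge\bar x(y_0+2\delta,t)-2\delta$. Therefore
$$\mathcal E_{v,P}(\bar x';D_0)\le2\theta^8E.$$

The quadratic Taylor polynomial of $\varphi$ at the origin is a combination of $1$, $t$ and $t^2-r^2/3$. Up to constant factors, these are the derivatives of $Q$ with respect to $h$, $t_*$ and $q$. So there is a parabolic profile $Q'$, with $|t_*'|+|q'-q|\le C\sqrt E$, such that on $D'=(0,\theta^3]\times[t_*'-4\theta,t_*'+4\theta]$ we have
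$$|v-Q'_t|\le C\theta^2\sqrt E,\qquad|P/(q'y)-1|\le C\theta\sqrt E.$$
By (9), $\mathcal E_{Q'}(\bar x';D')\le C\theta^8E$, with $C$ independent of $\theta$.

Passing to scale $\theta^3k$ multiplies the excess by $\theta^{-6}$. Fix $\theta$ so that $C\theta^2\le\theta$. The new value of $E$ is at least $\theta E$, since $c_2$ is small. Together with the bound $C\delta^3$ of Lemma 6(iii), this proves (F1) at the new scale.

*Uniform bounds.* Let $u=\bar x-Q$. By (9) and Jensen's inequality, the time average of $u$ differs from its value $h_1$ at $y=1$ by at most $C(\sqrt E\,y^{-1/6}+E/y)$. Every interval of length $\sqrt E$ contains a $y$ for which $u(y,\cdot)$ has oscillation $O(E^{1/4})$. By monotonicity and (11),
$$|X-Q-h_1|\le CS^{-250}\qquad\text{for }S^{-402}\le y\le\tfrac12,\ |t|\le4.$$
In particular $|h_1|\le2/S$. Apply Lemma 8 to $\rho$ and to the tangents of $Q(0,\cdot)+h_1+S^{-200}$ at the times $|t|\le1$. Its remaining hypotheses follow from (F2). We obtain
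$$|X-Q-h_1|\le3S^{-20}\qquad\text{on }(0,\tfrac12]\times[-1,1].$$

The excess does not depend on $h'$, so we may put $h'=h+h_1$. The last bound gives the first part of (F2) at the new scale, for $X$ and hence for $\bar x'$. The second part follows from the old (F2), since $8q>15$.

Finally, Lemma 7 gives a typical rectangle at the new scale $k'=\theta^3k$, with $k'\le m'\le1.1k'$ and with ends at distance between $4.5$ and $5$ from $t_*'$. This is (F3). ∎

*Proof of Proposition 1.* The first claim is contained in Lemma 9. Let $\theta_0$ be a power of $\theta$ of order $\mu^{-c_1/10}$, and put $k_0=p\theta_0^3$. Let $Q$ be the parabolic profile with $q=2$ that has the same summit as $Q^*$. At scale $k_0$, the two profiles and their velocities differ by $O(\theta_0^2)$ on $D$, and the ratio of their pressures $P$ is $1+O(\theta_0^2)$.

So Lemma 9 and (9) bound all the errors in (F1) and (F2) at scale $k_0$ by $C\mu^{-c_1/5}$. This suffices if $c_2$ is small. For (F3), start from the whole watermelon and apply Lemma 7 at the scales $p\theta^{3j}\ge k_0$, as at the end of the last proof. Lemma 9 supplies (G1) and the bounds on the heights. Hence $k_0$ is flat with probability tending to one.

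We fix $A$ so large that all the values of $S$ used are permitted. The events $\Omega_k$, for $k=p\theta^{3j}\ge k_1$, hold simultaneously with probability close to one if $k_1$ is large. The changes of $q$ in Lemma 11 sum to at most $Ck_1^{-c}+o(1)$, because $k$ and $g$ both vary geometrically. So all scales down to $k_1$ are flat. By (F2), $H_{n,p}-h=O(1/S)$ and $t_{\max}-t_*=O(S^{-1/2})$. This gives (4). ∎

## 5. Proof of Theorem 1: The upper branches

A sequence of strictly ordered continuous curves is *Brownian Gibbs* if, given everything else, any finite block of them on a bounded interval consists of standard Brownian bridges conditioned to avoid each other and the neighbouring curves. The ensemble $\mathcal B$ has this property [8]. We use the following theorem of Aggarwal and Huang.

**Theorem** ([2, Theorem 2.9]). *Let $(\mathcal L_i(t))_{i\ge1,\,t\in\mathbb R}$ be Brownian Gibbs. Suppose that for each $\varepsilon>0$ there is $K$ such that*
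$$\mathbb P\{|\mathcal L_1(t)+2^{-1/2}t^2|\le\varepsilon t^2+K\}\ge1-\varepsilon\qquad\text{for all }t.$$
*Then $\mathcal L$ has the law of $(\mathcal B_i(t)+\mathfrak lt+\mathfrak c)$, with $(\mathfrak l,\mathfrak c)$ independent of $\mathcal B$.*

We first prove tightness around the random summit. Then we show that the position of the summit is tight, and finally that the shift is deterministic. In this section the scale $k$ stays bounded as $n\to\infty$, so that $g$, $W$ and $\sqrt T$ are all of order $\sigma$.

**Lemma 12.** *The ensembles $\sigma^{-1}(X_i(t_{\max}+\sigma^2t)-H_{n,p})$ are tight. Their limit points are continuous and strictly ordered.*

*Proof.* Fix a rectangle at scale $k$ and condition on its outside. By Lemma 5 and the proof of Lemma 6, the law of its filling on $[a+\tau_0,b-\tau_0]$, restricted to the event that it is good, is at most $C_k$ times the law of a sub-Markov process. The initial distribution of this process has point masses at most $C_kg^{-m}$, on a box of side $C_kg$.

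The increments of its $i$-th branch are those of $\xi_i$, up to $O(\sum N_j)$ lattice units. Here the $\xi_i$ are free walkers independent of the initial positions, and $\sum N_j$ is tight by (5). This gives the modulus of continuity.

If $\min_td_i\le\varepsilon g$ for some $i<m$, then, given the $\xi$'s, the initial gap lies in an interval of length $\varepsilon g+O(\sum N_j)$. So this event has probability at most $C_k\varepsilon+o(1)$.

When the scale $k$ is flat, the good rectangles that contain the top $k/2$ branches on $|t-t_{\max}|\le1$ have measure at least $1$. Integrating the preceding bounds over the rectangles satisfying (G1), we transfer them to these branches. Their heights are controlled by (F2). Since $k$ can be taken arbitrarily large, the lemma follows. ∎

Let $m_n$ be a median of $H_{n,p}$, and put $\mathcal L^n_i(t)=\sigma^{-1}(X_i(\sigma^2t)-m_n)$.

**Lemma 13.** *The ensembles $\mathcal L^n$ are tight. Every limit point has the law of $\mathcal B+\mathfrak c$, with $\mathfrak c$ independent of $\mathcal B$.*

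*Proof.* Let $X'$ be an independent watermelon. Work at scale $k$, and fix an interval $[s,t]$ of length $\frac12$. Consider the chord of $X_1$ over this interval. Let $\mathcal D$ be the event that:

- $d_1>R$ on $[s,t]$, and the slope of the chord is bounded by a given constant;
- $X_1$ lies at least $\frac1{20}$ above the chord at the midpoint;
- $X_1'$ stays at least $\frac12$ below the chord.

On $\mathcal D$, delete the top walker of $X$ on $(s,t)$. Insert into $X'$ a walker with the same endpoints that stays within $\frac1{100}$ of the chord. The result is a pair counted in Lemma 4. Since $W^2/T=k$, the invariance principle shows that, for large $n$, the possible deleted trajectories have at most $Ce^{-ck}$ times the weight of the inserted ones. Hence
$$\mathbb P(\mathcal D)\le Ce^{-ck}\,\mathbb P(\mathcal D^*), \tag{13}$$
where $\mathcal D^*$ is the image under the injection of Lemma 4. The same holds for any subevent of $\mathcal D$.

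Suppose that both watermelons satisfy (4) with $\varepsilon=10^{-3}$, and that $H\ge H'$ for their heights. Suppose also that $H-H'>2$ or $|t_{\max}-t'_{\max}|>4$. Then, outside an event of vanishing probability, $\mathcal D$ holds for the interval centred at the point $j/10$ nearest to $t_{\max}$.

In any resulting image, consider the set of times at which the highest occupied site is within $\frac12$ of its overall maximum. This set contains $j/10$ and is covered by two intervals of length $2$. So each image arises from at most $50$ values of $j$. Summing (13) over $j$, we see that the event under consideration has probability at most $Ce^{-ck}+o(1)$.

Since $k$ is arbitrarily large, $(H-H')/\sigma$ and $(t_{\max}-t_{\max}')/\sigma^2$ are tight, in lattice units. Hence $(H-m_n)/\sigma$ is tight. By time reversal and (4), so is $t_{\max}/\sigma^2$. Lemma 12 now gives the tightness of $\mathcal L^n$.

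Let $\mathcal L$ be a limit point. On any fixed rescaled interval, the event that $d_1,\dots,d_m>R$ throughout has probability tending to one. Given this event and the outside, the top $m$ branches are independent random walk bridges conditioned on it. The limiting boundary data are strictly ordered, so the invariance principle shows that $\mathcal L$ is Brownian Gibbs.

The parabola in (4) is $W(t/T)^2=2^{-1/2}t^2/\sigma^3$ in lattice units. So (4) gives the hypothesis of the theorem above, and $\mathcal L=\mathcal B+\mathfrak lt+\mathfrak c$ in law.

Suppose that $\mathfrak l$ is not constant. Then $\mathbb P\{\mathfrak l>\mathfrak l'\}=\eta>0$ for an independent copy. Fix a large $k$ and move $[s,t]$ far to the right. By stationarity of $\mathcal A$, and with a suitable bound on the slope, $\mathcal D$ has limiting probability at least $\eta/2$. This contradicts (13). So $\mathfrak l$ is constant, and it is zero by time reversal. ∎

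**Lemma 14.** *In Lemma 13, $\mathfrak c$ is almost surely constant.*

*Proof.* Fix $\tau\ge1$. For $z\in\mathbb R^2$, let $u=(-\tau,x)$ and $v=(\tau,y)$, where $x=z_1-2^{-1/2}\tau^2$ and $y=z_2-2^{-1/2}\tau^2$. For a real number $\iota$ we write $z+\iota=(z_1+\iota,z_2+\iota)$.

*Step 1: amplitudes in the limit.* Consider a Brownian Gibbs ensemble, and condition on the outside of the top $m$ curves on $[-m,m]$, where $m>\tau$. Let $a_i$ and $b_j$ be their endpoints. Let $\Gamma$ be the heat kernel killed on curve $m+1$, and put $Z=\det\Gamma(a_i,b_j)$. With $u'$ ranging below $u$ at time $-\tau$ and $v'$ ranging below $v$ at time $\tau$, define
$$\mathbf M_{ij}=\iint\Gamma(a_i,u')\Gamma(u',v')\Gamma(v',b_j),\qquad\mathbf e_i=\Gamma(a_i,u),\qquad\mathbf f'_j=\Gamma(v,b_j),$$
$$\mathbf e'_i=\int\Gamma(a_i,u')\Gamma(u',v),\qquad\mathbf f_j=\int\Gamma(u,v')\Gamma(v',b_j).$$
By the formulae of Karlin–McGregor and Cauchy–Binet, $F_m=\det\mathbf M/Z$ is the conditional probability that the top curve passes below $u$ and below $v$. The same formulae express the Brownian versions of $A^\pm$ in this box as bordered determinants:
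$$a_m^+=F_m\cdot\big(\Gamma(u,v)-\mathbf f\,\mathbf M^{-1}\mathbf e'\big),\qquad a_m^-=F_m\cdot\mathbf f'\mathbf M^{-1}\mathbf e.$$
They are zero unless $u$ and $v$ lie above the floor. We have $\partial_x\mathbf M=\mathbf e\mathbf f$, $\partial_y\mathbf M=\mathbf e'\mathbf f'$ and $\partial_x\partial_y\mathbf M=\Gamma(u,v)\,\mathbf e\mathbf f'$. Differentiating $\log\det\mathbf M$ twice therefore gives
$$a_m^+a_m^-=F_m\,\partial_x\partial_yF_m-\partial_xF_m\,\partial_yF_m. \tag{14}$$

On the lattice, $A^\pm$ is at least the expectation of the corresponding ratio of weights in the box, where we keep only configurations whose gaps in the box exceed $R$. Multiplied by $\sigma$, this ratio converges to $a_m^\pm$, by the local limit theorem and the invariance principle. Lemma 4 and Fatou's lemma give $\int\mathbb Ea_m^+\,\mathbb Ea_m^-\,dz\le1$ for $\mathcal L$.

Let $\alpha^\pm(z)$ denote $\mathbb Ea_m^\pm$ for $\mathcal B$. Since $\mathcal L=\mathcal B+\mathfrak c$, the last inequality reads
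$$\mathbb E\int\alpha^+(z+\mathfrak c'-\mathfrak c)\,\alpha^-(z)\,dz\le1,$$
with $\mathfrak c'$ an independent copy of $\mathfrak c$. Suppose that $\mathfrak c$ is not constant, so that $\mathbb P\{\eta\le\mathfrak c'-\mathfrak c\le1/\eta\}\ge\eta$ for some $\eta>0$. Then for every $\tau$ and $m$ there is $\iota\in[\eta,1/\eta]$ with
$$\int\alpha^+(z+\iota)\,\alpha^-(z)\,dz\le1/\eta. \tag{15}$$

*Step 2: without a shift, the product is at least polynomially small.* The intersection over $m$ of the outside $\sigma$-fields of $\mathcal B$ is trivial. Indeed, conditioned on an event in it, or on the complement, $\mathcal B$ satisfies the theorem of Aggarwal and Huang. Mixing the two laws shows that adding some independent affine function preserves the law of $\mathcal B$. By characteristic functions, this affine function is zero. So the conditioning has no effect.

For almost every $z$, the four quantities on the right of (14) are reversed martingales in $m$. Hence $a_m^+a_m^-\to F^2\partial_x\partial_y\log F$ almost surely, where $F$ is the joint distribution function of $\mathcal B_1(\mp\tau)$.

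In the variables $s_j=\sqrt2z_j$, the function $F$ is the Fredholm determinant of the $2\times2$ extended Airy kernel on $L^2(s_1,\infty)\oplus L^2(s_2,\infty)$. Thus
$$\partial_{s_1}\partial_{s_2}\log F=-\mathcal R_{12}(s_1,s_2)\,\mathcal R_{21}(s_2,s_1),$$
where $\mathcal R$ is the resolvent kernel. The off-diagonal blocks of the extended kernel are $\pm(2\tau)^{-1}\mathrm{Ai}\otimes\mathrm{Ai}+O(\tau^{-2})$, as in Widom's computation [24]. Block inversion gives
$$\mathcal R_{12}(s_1,s_2),\ -\mathcal R_{21}(s_2,s_1)=(2\tau)^{-1}\mathsf q(s_1)\mathsf q(s_2)+O(\tau^{-2})$$
uniformly on compact sets. Here $\mathsf q(s)=((1-K_{\mathrm{Ai}}\mathbf 1_{(s,\infty)})^{-1}\mathrm{Ai})(s)$ is the Hastings–McLeod function, which is positive.

By Cauchy–Schwarz and Fatou's lemma, for each compact set $\mathcal K$ and large $\tau$ we can choose $m$ so that
$$\alpha^+\alpha^-\ge c_{\mathcal K}\,\tau^{-2}\quad\text{on $\mathcal K$, outside a set of measure }1/\tau. \tag{16}$$

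*Step 3: with a large shift, the product is exponentially large.* Write a path from $u$ to $v$ as $\beta(t)-2^{-1/2}t^2$. By Cameron–Martin, its Brownian weight is that of $\beta$ multiplied by
$$\Theta(z)\exp\Big(-\sqrt2\int_{-\tau}^\tau\beta\Big),\qquad\Theta(z)=\exp\big(\sqrt2\,\tau(z_1+z_2)-\tfrac23\tau^3\big).$$

For the top curve of $\mathcal B$, the process $\beta=2^{-1/2}\mathcal A_1$ is stationary. With probability at least $\frac12$, its two endpoints lie in a fixed square $\mathcal K_0$ and $\int\beta\ge-C\tau$. The density of this event in $z$ is bounded uniformly in $\tau$, by the two-point correlation function. So it is at least $c$ on a set of measure at least $c$. It is also at most $\alpha^-(z)$ times the free weight of the paths with $\int\beta\ge-C\tau$. Therefore
$$\alpha^-(z)\ge\Theta(z)^{-1}e^{-C_1\tau} \tag{17}$$
on a subset of $\mathcal K_0$ of measure at least $c$.

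Next, $\alpha^+(z)$ is the expected weight of the paths from $u$ to $v$ that stay above $\mathcal B_1$. The maxima of $\mathcal A_1$ over unit intervals have a finite second moment, by (19) below. So with probability at least $\frac12$, their squares sum to at most $C\tau$, and those at the two ends are bounded. If both coordinates of $z$ exceed a constant $C_2$, we can then keep $\beta$ in a tube of unit width around a polygonal majorant of these maxima. This gives
$$\alpha^+(z)\ge\Theta(z)e^{-C_1\tau} \tag{18}$$
for large $\tau$, uniformly on compact sets of such $z$. The constant $C_1$ does not depend on the compact set.

*Step 4: the contradiction.* Fix an integer $N$ so large that $2\sqrt2N\eta>2C_1+1$ and that all points of $\mathcal K_0+N\eta$ have coordinates above $C_2$. Apply (16) with $\mathcal K=\mathcal K_0+[0,N/\eta]$. By (15), we have $\alpha^+(z+\iota)\alpha^-(z)\le\tau$ outside a set of measure $1/(\eta\tau)$.

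For large $\tau$ we can thus find a point $z$ satisfying (17) such that none of $z,z+\iota,\dots,z+N\iota$ lies in either exceptional set. Then
$$\alpha^+(z+N\iota)\,\alpha^-(z)=\frac{\prod_{j=0}^{N-1}\alpha^+(z+(j+1)\iota)\,\alpha^-(z+j\iota)}{\prod_{j=1}^{N-1}\alpha^+(z+j\iota)\,\alpha^-(z+j\iota)}\le C\tau^{3N}.$$
By (17) and (18), the left side is at least $\exp(2\sqrt2N\iota\tau-2C_1\tau)\ge e^\tau$. This is impossible for large $\tau$. ∎

*Proof of Theorem 1.* We use the identity of Johansson [16] (see also [9]),
$$\mathbb P\Big\{\max_t\big(\mathcal A_1(t)-t^2\big)\le x\Big\}=F_1(4^{1/3}x). \tag{19}$$
By Lemmas 13 and 14, every limit point of $\mathcal L^n$ is $\mathcal B+\mathfrak c$ for a constant $\mathfrak c$. Since $t_{\max}/\sigma^2$ is tight, $\max\mathcal L_1^n$ converges to $\max\mathcal B_1+\mathfrak c$ along the same subsequence.

Now $0$ is a median of $\max\mathcal L^n_1$, and by (19) the variable $\max\mathcal B_1$ has a unique median $m_*$. Hence $\mathfrak c=-m_*$ for every limit point. The theorem follows with $h_{n,p}=m_n-\sigma m_*$, which is $(2+o(1))\sqrt{np}$ by Proposition 1. ∎

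## 6. Proof of Theorem 2: A limit law for the height

By Theorem 1 and the tightness of $t_{\max}/\sigma^2$,
$$\frac{H_{n,p}-h_{n,p}}\sigma\longrightarrow\max_t\mathcal B_1(t)$$
in distribution. By (19), the limit is $2^{-7/6}$ times a random variable with distribution function $F_1$. Since $2^{-7/6}\sigma=2^{-4/3}n^{1/2}p^{-1/6}$, this proves the theorem. ∎

## References

1. A. Aggarwal. Universality for lozenge tiling local statistics. *Ann. of Math.* 198 (2023).
2. A. Aggarwal and J. Huang. Strong characterization for the Airy line ensemble. *Invent. Math.*, doi:10.1007/s00222-025-01381-6; arXiv:2308.11908.
3. J. Agerskov, R. Reuvers and J. P. Solovej. Ground state energy of dilute Bose gases in 1D. arXiv:2203.17183.
4. M. Aizenman, M. Laínz Valcázar and S. Warzel. Pfaffian correlation functions of planar dimer covers. arXiv:1609.02824.
5. A. Ayyer, S. Chhita and K. Johansson. GOE fluctuations for the maximum of the top path in alternating sign matrices. *Duke Math. J.* 172 (2023).
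6. J. Baik and T. Suidan. Random matrix central limit theorems for nonintersecting random walks. *Ann. Probab.* 35 (2007).
7. N. G. de Bruijn, D. E. Knuth and S. O. Rice. The average height of planted plane trees. In *Graph Theory and Computing*, Academic Press, 1972.
8. I. Corwin and A. Hammond. Brownian Gibbs property for Airy line ensembles. *Invent. Math.* 195 (2014).
9. I. Corwin, J. Quastel and D. Remenik. Continuum statistics of the Airy$_2$ process. *Comm. Math. Phys.* 317 (2013).
10. D. Dauvergne, M. Nica and B. Virág. Uniform convergence to the Airy line ensemble. arXiv:1907.10160.
11. D. Denisov, W. FitzGerald and V. Wachtel. Ordered random walks and the Airy line ensemble. arXiv:2411.17827.
12. T. Feierl. The height of watermelons with wall. arXiv:0802.2691.
13. P. L. Ferrari, M. Prähofer and H. Spohn. Fluctuations of an atomic ledge bordering a crystalline facet. *Phys. Rev. E* 69 (2004).
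14. M. E. Fisher. Walks, walls, wetting, and melting. *J. Statist. Phys.* 34 (1984).
15. P. J. Forrester, S. N. Majumdar and G. Schehr. Non-intersecting Brownian walkers and Yang–Mills theory on the sphere. *Nuclear Phys. B* 844 (2011).
16. K. Johansson. Discrete polynuclear growth and determinantal processes. *Comm. Math. Phys.* 242 (2003).
17. J. Komlós, P. Major and G. Tusnády. An approximation of partial sums of independent RV's, and the sample DF. II. *Z. Wahrsch. Verw. Gebiete* 34 (1976).
18. Y. Liao. The Airy line ensemble at the edge of uniform alternating sign matrices. arXiv:2609.20603.
19. Y. Liao and J. Zhang. Arctic edge fluctuations of the domain-wall six-vertex model. arXiv:2612.09921.
20. K. Liechty. Nonintersecting Brownian motions on the half-line and discrete Gaussian orthogonal polynomials. arXiv:1111.4239.
21. S. Luckhaus. Partial Hölder continuity for minima of certain energies among maps into a Riemannian manifold. *Indiana Univ. Math. J.* 37 (1988).
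22. A. Matytsin. On the large-$N$ limit of the Itzykson–Zuber integral. *Nuclear Phys. B* 411 (1994).
23. J.-M. Stéphan. Free fermions at the edge of interacting systems. arXiv:1901.02770.
24. H. Widom. On asymptotics for the Airy process. arXiv:math/0308157.
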